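\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\vc}{\mathrm{vc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SH}{\textup{SH}}

\title{The Square-Root Inapproximability of the\\ Set Cover and Dominating Set Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Set cover instances with $m$ sets cannot be approximated with ratio $m^{1/2-\eps}$ in polynomial time, unless 3-SAT is solvable in time $2^{n^{1-\delta}}$ for some $\delta>0$. Ratio $O(\sqrt m)$ is achievable, so this determines the optimal exponent in a question studied by Nelson in 2007. The earlier lower bounds are of the form $m^{o(1)}$. The same threshold holds for the dominating set problem, with the vertex cover number in place of $m$. For every smaller polynomial ratio we also determine the optimal exponent of the running time.
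\end{abstract}

\section{Introduction}

The set cover problem, whose graph version is the dominating set problem, has been known to be NP-hard since the work of Karp~\cite{kar}. An instance has two natural sizes: the number $N$ of elements and the number $m$ of sets. In terms of $N$, its approximability is settled. The greedy algorithm has ratio $1+\ln N$~\cite{joh,lov,chv}, and a long line of work~\cite{ly,fei,mos,ds} showed that ratio $(1-\eps)\ln N$ is NP-hard. In those hard instances $N$ is polynomial in $m$. In general, however, $N$ can be exponential in $m$, and then the greedy guarantee is no better than taking every set. Nelson~\cite{nel} therefore asked for the best ratio that depends on $m$ alone. Assuming that SAT has no slightly subexponential algorithm, he ruled out
\[
2^{(\log m)^{1-1/(\log\log m)^c}}\qquad\text{for every } c<1/2 .
\]
The first version of his note conjectured that even $m^{1-\eps}$ is impossible. That conjecture is too strong, since ratio $O(\sqrt m)$ is easy to achieve. To our knowledge, no lower bound $m^{\Omega(1)}$ has been derived from a standard assumption.

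Parameterized complexity also measures the ratio by something other than the input size. Chen and Lin~\cite{cl} excluded constant-ratio fpt approximations of the domination number $\gamma(G)$ under $\mathrm{FPT}\ne\mathrm W[1]$. They asked whether assumptions stronger than $\mathrm P\neq\mathrm{NP}$ can be used to match or surpass the classical lower bounds. Their result has since been extended to every ratio that is a computable function of $\gamma(G)$~\cite{klm}. With the parameter $m$ the situation is different. Exhaustive search is already an fpt-algorithm, and an $r$-approximation takes time $2^{\lceil m/r\rceil}$ up to a polynomial factor~\cite{ckw,bep}. The question here is whether this simple trade-off is the best possible.

\subsection*{Our results}
We answer both questions up to arbitrarily small constants in the exponents. Our assumption is the \emph{satisfiability hypothesis} (\SH) of Stearns and Hunt~\cite{sh}: for no $\eps>0$ can 3-SAT be decided in time $2^{O(z^{1-\eps})}$, where $z$ is the number of variables plus the number of clauses. The recently announced refutations of the exponential time hypothesis are consistent with \SH; see~\cite{mit}.

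\begin{theo}\label{thm:one}
Assume \SH\ and let $0<\eps\le 1/2$. Then no algorithm with running time polynomial in $m$ and $N$ approximates the set cover problem with ratio $m^{1/2-\eps}$.
\end{theo}

One cannot expect to prove this by a polynomial time reduction from SAT. Because of the greedy algorithm, a gap $m^{\Omega(1)}$ forces $m\le(\log N)^{O(1)}$, and exhaustive search would then decide SAT in quasi-polynomial time.

For graphs, the role of $m$ is played by the vertex cover number $\vc(G)$.

\begin{cor}\label{cor:ds}
The dominating set problem has a polynomial time approximation with ratio $O(\sqrt{\vc(G)})$. Under \SH, for $0\le\alpha<1/2$ and $0\le\beta<1-\alpha$, it has no approximation with ratio $\vc(G)^\alpha$ and running time $2^{\vc(G)^\beta}\cdot|G|^{O(1)}$.
\end{cor}

Both lower bounds are special cases of an unconditional statement.

\begin{theo}\label{thm:two}
Let $0\le\alpha<1/2$ and $\beta\ge0$, and suppose that the set cover problem can be approximated with ratio $m^\alpha$ in time $2^{m^\beta}\cdot(mN)^{O(1)}$. Then for every $\eps>0$, 3-SAT can be decided in time $2^{O(z^{\theta+\eps})}$, where
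\[
\theta:=\frac{\max\{\alpha,\beta\}}{1-\alpha}.
\]
\end{theo}

Under \SH\ this forces $\beta\ge1-\alpha$, which matches the known algorithm. So there is a sharp transition. Every ratio $m^\alpha$ with $\alpha<1/2$ costs time $2^{m^{1-\alpha-o(1)}}$, while ratio $O(\sqrt m)$ costs polynomial time. Theorem~\ref{thm:two} is also meaningful if \SH\ fails. As long as NP is not contained in $\bigcap_{\eps>0}\mathrm{DTIME}(2^{n^\eps})$, it rules out \emph{some} ratio $m^{\alpha}$ with $\alpha>0$ in polynomial time.

The reduction also gives the threshold for every exponential universe size.

\begin{cor}\label{cor:curve}
Let $0<\beta<1$ and $\mu:=\min\{\beta,1-\beta\}$. On instances with $N=2^{\lceil m^\beta\rceil}$, ratio $O(m^\mu)$ is achievable in polynomial time. Under \SH, ratio $m^{\mu-\eps}$ is not, for any $0<\eps<\mu$.
\end{cor}

The proof starts from a formula with $n$ clauses and writes the low-degree extension of an assignment on the axis-parallel lines of a grid. A small cover amounts to a short list of polynomials on most lines. An element of the universe describes a few such lists and certifies that they contain no consistent solution. Listing all these certificates is affordable only if each mentions very few lines. Our main step shows that $n^{o(1)}$ lines suffice, even when the lists have size almost $n$.

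Two limitations should be stated. Unlike~\cite{cl}, we use a PCP theorem. Also, our results do not settle the two main open questions for the parameter $\gamma(G)$: whether superconstant ratios are $\mathrm W[2]$-hard, and whether ratio $(1-\eps)\ln N$ is $\mathrm W[1]$-hard.

\subsection*{Related work}
Nelson's bound combines the reduction of Lund and Yannakakis~\cite{ly} with the hardness of label cover due to Dinur and Safra~\cite{dsa}. A polynomial ratio along this route would require polynomial hardness of label cover, as predicted by the Projection Games Conjecture~\cite{mos}. We avoid label cover altogether. Nearly tight trade-offs between ratio and time were obtained for independent set in~\cite{cln} and for several other problems in~\cite{blp}.

For the solution size $k$ as parameter, the results of~\cite{cl,klm} were strengthened in~\cite{lin,lrsw}. Most recently, Lin and Zheng~\cite{lz} and Guruswami and Ren~\cite{gr} proved $\mathrm W[1]$-hardness of ratio $\Omega_k(\log m/\log\log m)$. These ratios are at most logarithmic in $m$.

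Several ingredients of our proof come from earlier work. Dispersers go back to Sipser~\cite{sip}, and Umans~\cite{uma} used them to create gaps in minimization problems. Turning small rejecting sets into elements of the universe is the ``local acceptance family'' of Lin and Zheng~\cite{lz}, who also use list-recoverable codes; see~\cite{gr} for a related construction. Soundness against lists of labels is studied by Barto and Kozik~\cite{bk}. Decoding a tensor code from its values on a random subgrid is due to Gopalan, Guruswami and Raghavendra~\cite{ggr}, and was developed for list recovery in~\cite{hrw}. We apply this decoding when no global codeword is assumed to exist, in order to refute all local solutions on one small set of lines.

\subsection*{Organization of the paper}
Section~\ref{sec:pre} introduces the notation and builds a hypergraph from lists of polynomials. Section~\ref{sec:third} treats a two-dimensional grid, which already excludes ratios below $m^{1/3}$ and shows the main idea. Section~\ref{sec:main} handles higher dimensions and proves Theorems~\ref{thm:one} and~\ref{thm:two}. The corollaries are derived in Section~\ref{sec:consq}, and Section~\ref{sec:con} lists some open problems.

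\section{Preliminaries}\label{sec:pre}
We write $[n]:=\{1,\dots,n\}$, and $\log$ has base $2$. It is convenient to work with the dual form of set cover. A \emph{hypergraph} $H=(V,E)$ has $m$ vertices and $N$ edges, which are nonempty subsets of $V$; repeated edges are allowed. A \emph{hitting set} is a subset of $V$ that meets every edge, and $\tau(H)$ is the minimum size of a hitting set.
\begin{center}
\fbox{\begin{tabular}{rl}
\multicolumn{2}{l}{\textsc{Min-Hitting-Set}}\\
\textit{Instance:}& A hypergraph $H$.\\
\textit{Solution:}& A hitting set $S$ of $H$.\\
\textit{Cost:}& $|S|$.\\
\textit{Goal:}& $\min$.
\end{tabular}}
\end{center}
Reading vertices as sets and edges as elements gives exactly the set cover problem with $m$ sets and $N$ elements.

\subsection*{Gap formulas}
We use Dinur's quasi-linear PCP theorem, which builds on~\cite{bs}. The bound on occurrences is obtained by the linear-size expander replacement of~\cite{py}.

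\begin{theo}[\cite{din}]\label{thm:pcp}
There are constants $0<\delta<1$ and $\Delta\in\mathbb N$ and a polynomial time algorithm that maps every 3-CNF formula $\psi$ of size $z$ to a 3-CNF formula $\varphi$ with $n\le z\cdot(\log z)^{O(1)}$ clauses, such that every variable of $\varphi$ occurs in at least one and at most $\Delta$ clauses, and:
\begin{enumerate}
\item[(1)] if $\psi$ is satisfiable, then so is $\varphi$;
\item[(2)] otherwise, every assignment violates at least $\delta n$ clauses of $\varphi$.
\end{enumerate}
\end{theo}

We fix $\delta$ and $\Delta$ and call the outputs $\varphi$ \emph{gap formulas}. Throughout, $n$ is the number of clauses of a gap formula and is assumed to be sufficiently large. An algorithm that decides gap formulas in time $2^{n^{\theta+o(1)}}$, with $\theta>0$, decides 3-SAT in time $2^{z^{\theta+o(1)}}$.

\begin{lem}\label{lem:kill}
Let $C$ be a set of clauses of $\varphi$. Suppose we have at most $A\ge 1$ assignments, each violating at least $\delta n/2$ clauses of $C$. Then there is a set of at most $\lfloor(2/\delta)\ln A\rfloor+1$ clauses of $C$ that contains a violated clause for each of these assignments.
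\end{lem}
\begin{proof}
Draw $t:=\lfloor(2/\delta)\ln A\rfloor+1$ clauses from $C$ independently and uniformly. Some assignment satisfies all of them with probability at most $A(1-\delta/2)^t<1$.
\end{proof}

\subsection*{Dispersers}
\begin{lem}\label{lem:disp}
Let $k\ge1$, $q\ge2$, and let $\cP$ be a set of size at most $2^k$. In time $2^{O(q+k\log q)}$ one can assign to every $g\in\cP$ a nonempty set $\Gamma(g)\subseteq[q]$ of size at most $k$, such that every $Y\subseteq[q]$ with $|Y|\le q/2$ satisfies
\[
\big|\{g\in\cP\mid\Gamma(g)\subseteq Y\}\big|\le q+1 .
\]
\end{lem}
\begin{proof}
We choose the sets one at a time. Let $c(Y)$ be the number of sets chosen so far that lie in $Y$, and let $\Phi:=\sum_{|Y|\le q/2}2^{c(Y)}$. Initially $\Phi\le2^q$. If the next set consists of $k$ independent uniform elements of $[q]$, it lies in a given $Y$ with probability at most $2^{-k}$. Hence some choice multiplies $\Phi$ by at most $1+2^{-k}$, and we find one by trying all $q^k$ choices. At the end $\Phi\le e\cdot2^q<2^{q+2}$, so $c(Y)\le q+1$ for every $Y$.
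\end{proof}

\subsection{From lists of polynomials to hypergraphs}
Let $\varphi$ be a gap formula and $d\ge2$. Put $b:=\lceil(3n)^{1/d}\rceil$, let $p$ be the least prime with $p\ge2b$, and let $\F$ be the field with $p$ elements. Since $p\le4b\le8(3n)^{1/d}$,
\begin{equation}\label{eq:p}
3n\le p^d\le3\cdot8^d\cdot n .
\end{equation}
The formula has at most $3n$ variables, and we identify them with distinct points of $[b]^d\subseteq\F^d$. A function with values in $\F$ is read as a truth assignment by taking $0$ as false and every other value as true.

A \emph{line in direction $j$} is a set
\[
(a_1,\dots,a_{j-1},*,a_{j+1},\dots,a_d):=\{x\in\F^d\mid x_i=a_i\text{ for all }i\ne j\}.
\]
Let $\cL$ be the set of all lines, so $|\cL|=dp^{d-1}$. If $f$ is defined on a line $\ell$ in direction $j$, we regard the restriction $f|_\ell$ as a function of the $j$th coordinate. Let $\cP$ be the set of univariate polynomials over $\F$ of degree less than $b$, and let $k:=\lceil b\log p\rceil$, so $|\cP|\le2^k$.

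A set $R\subseteq\F$ \emph{separates} $\Lambda\subseteq\cP$ if distinct members of $\Lambda$ have distinct restrictions to $R$. Distinct members of $\cP$ agree on fewer than $p/2$ points. So if $R$ consists of $s$ independent uniform samples, then
\begin{equation}\label{eq:sep}
\Pr[R\text{ does not separate }\Lambda]\le|\Lambda|^2\cdot2^{-s}.
\end{equation}

For $W\subseteq\cL$, a \emph{local solution on $W$} is a function $f:\bigcup W\to\F$ such that $f|_\ell\in\cP$ for every $\ell\in W$, and $f$ satisfies every clause whose variables all lie in $\bigcup W$.

\begin{lem}\label{lem:hyper}
Given $\varphi$, $d\ge2$, $q\ge2$ and $w\ge1$, one can construct in time $2^{O(wq+w\log|\cL|+k\log q)}$ a hypergraph $H$ with $q|\cL|$ vertices and with at least one and at most $|\cL|^w2^{wq}$ edges, each of size at most $wq$, which has the following properties.
\begin{enumerate}
\item[(H1)] If $\varphi$ is satisfiable, then $\tau(H)\le k|\cL|$.
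\item[(H2)] Let $S$ be a hitting set of $H$. Then one can call at most $2|S|/q$ lines \emph{heavy} and the others \emph{light}, and give every light line $\ell$ a list $\Lambda_\ell\subseteq\cP$ of size at most $q+1$, so that every nonempty set $W$ of at most $w$ light lines has a local solution $f$ with $f|_\ell\in\Lambda_\ell$ for all $\ell\in W$.
\end{enumerate}
\end{lem}
\begin{proof}
Compute $\Gamma$ by Lemma~\ref{lem:disp}. The vertex set of $H$ is $\cL\times[q]$. A \emph{pattern} consists of a set $W\subseteq\cL$ with $1\le|W|\le w$ and, for each $\ell\in W$, a set $Y_\ell\subseteq[q]$ of size at most $q/2$. The pattern is \emph{rejecting} if no local solution $f$ on $W$ has $\Gamma(f|_\ell)\subseteq Y_\ell$ for all $\ell\in W$. For every rejecting pattern, $H$ has the nonempty edge
\[
\{(\ell,y)\mid\ell\in W\text{ and }y\in[q]\setminus Y_\ell\}.
\]
A pattern with $Y_\ell=\emptyset$ is rejecting, so $H$ has an edge. There are at most $|\cL|^w2^{wq}$ patterns. To test one, we scan $\cP$ to find for each $\ell\in W$ the at most $q+1$ polynomials $g$ with $\Gamma(g)\subseteq Y_\ell$, and then try all their combinations. As $n\le|\cL|^2$, this gives the stated running time.

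For (H1), take a satisfying assignment with values $0$ and $1$. By interpolation on $[b]^d$, it extends to a polynomial $f:\F^d\to\F$ of degree less than $b$ in each variable. Put
\[
S:=\{(\ell,y)\mid\ell\in\cL\text{ and }y\in\Gamma(f|_\ell)\},
\]
so $|S|\le k|\cL|$. The function $f$ restricts to a local solution on every $W$. Hence every rejecting pattern has a line $\ell\in W$ with $\Gamma(f|_\ell)\not\subseteq Y_\ell$, which means that $S$ meets its edge.

For (H2), let $Y_\ell:=\{y\mid(\ell,y)\in S\}$, and call $\ell$ heavy if $|Y_\ell|>q/2$. For light $\ell$, let $\Lambda_\ell:=\{g\in\cP\mid\Gamma(g)\subseteq Y_\ell\}$. If some $W$ had no local solution in these lists, then $W$ and the sets $Y_\ell$ would form a rejecting pattern whose edge is disjoint from $S$.
\end{proof}

\section{The Case of Ratios Below $m^{1/3}$}\label{sec:third}

We first take $d=2$. Although the result is subsumed by Theorem~\ref{thm:one}, its proof shows why a few lines can refute all the lists.

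\begin{theo}
Assume \SH\ and let $0\le\alpha<1/3$. Then \textsc{Min-Hitting-Set} has no polynomial time approximation with ratio $m^\alpha$.
\end{theo}
\begin{proof}
Choose $0<\eta<1/2$ with $(1/2-\eta)/(3/2-\eta)>\alpha$. For $d=2$ there are $p$ \emph{rows} $(*,a)$ and $p$ \emph{columns} $(a,*)$. Moreover $3n\le p^2\le192n$ and $k=O(\sqrt n\log n)$. Set
\[
q:=\lceil n^{1-\eta}\rceil,\quad s:=\big\lceil\log\big(4|\cL|(q+1)^2\big)\big\rceil,\quad t:=\lfloor(2/\delta)s\ln(q+1)\rfloor+1,\quad w:=s+3t .
\]
Then $w=O(\log^2n)$, and Lemma~\ref{lem:hyper} constructs $H$ in time $2^{n^{1-\eta+o(1)}}$. If $\varphi$ is satisfiable, then $\tau(H)\le2pk$.

\medskip\noindent\textit{Claim.} If $\varphi$ is unsatisfiable, then $\tau(H)>\delta pq/(800\Delta s)$.

\medskip\noindent\textit{Proof of the claim.} Otherwise (H2) gives lists with at most $h:=\delta p/(400\Delta s)$ heavy lines. Let $R$ consist of $s$ independent uniform elements of $\F$. Some row $(*,r)$ with $r\in R$ is heavy with probability at most $sh/p\le1/400$. By~\eqref{eq:sep}, $R$ fails to separate the list of some light column with probability at most $1/4$. Fix $R$ for which neither happens.

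Call a clause \emph{good} if all its variables lie in light columns. At most $\Delta hp\le\delta n/2$ clauses are not good.

A \emph{seed} $\xi$ is a choice of $g_r\in\Lambda_{(*,r)}$ for each $r\in R$. There are at most $(q+1)^s$ seeds. Each seed defines a function $f_\xi:\F^2\to\F$ as follows. On a light column $(a,*)$, at most one $g\in\Lambda_{(a,*)}$ has $g(r)=g_r(a)$ for all $r\in R$. If there is one, $f_\xi$ equals $g$ on that column. On all other columns $f_\xi$ is zero.

Every $f_\xi$ violates at least $\delta n/2$ good clauses. By Lemma~\ref{lem:kill}, there is a set $C_0$ of at most $t$ good clauses such that every $f_\xi$ violates one of them. Let $W$ consist of the rows $(*,r)$ with $r\in R$ and the columns containing a variable of $C_0$. These are at most $w$ light lines, so (H2) gives a local solution $f$ on $W$ within the lists. The rows of $f$ form a seed $\xi$, and $f$ agrees with $f_\xi$ on every column in $W$. Thus $f$ violates a clause of $C_0$, a contradiction.\hfill$\dashv$

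\medskip
The gap between the two cases is $\Omega(q/(sk))=n^{1/2-\eta-o(1)}$, whereas $m=2pq=n^{3/2-\eta+o(1)}$. So the gap exceeds $m^\alpha$. A polynomial time approximation with ratio $m^\alpha$ would decide gap formulas in time $2^{n^{1-\eta+o(1)}}$, contrary to \SH.
\end{proof}

\section{The Square-Root Inapproximability of \textsc{Min-Hitting-Set}}\label{sec:main}

The gap above falls short of $q$ by a factor of about $\sqrt n$, the length of a line. In higher dimensions the lines are shorter, and the loss drops to $n^{o(1)}$.

\begin{theo}[Main]\label{thm:main}
There is a constant $c$ for which the following holds with
\[
\lambda:=2^{c\sqrt{\log n}\,\log\log n}=n^{o(1)}.
\]
Given a gap formula $\varphi$ with $n$ clauses and an integer $2\le q\le n$, one can compute in time $2^{\lambda q}$ a hypergraph $H_q$ such that
\begin{enumerate}
\item[(i)] if $\varphi$ is satisfiable, then $\tau(H_q)\le\lambda n$;
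\item[(ii)] if $\varphi$ is unsatisfiable, then $\tau(H_q)>nq/\lambda$.
\end{enumerate}
Moreover, $nq/\lambda\le m\le\lambda nq$ and $1\le N\le2^{\lambda q}$, and every edge has size at most $\lambda q$.
\end{theo}

\begin{proof}[Proof of Theorems~\ref{thm:one} and~\ref{thm:two}]
Let $\mathbb A$ be an algorithm as in Theorem~\ref{thm:two}. Choose $\eta>0$ with $\alpha/(1-\alpha)+\eta<1$, and construct $H_q$ for
\begin{equation}\label{eq:q}
q:=\big\lceil n^{\frac{\alpha}{1-\alpha}+\eta}\big\rceil,\qquad\text{so that}\qquad m=n^{\frac1{1-\alpha}+\eta\pm o(1)} .
\end{equation}
Since $\alpha\eta<\eta$, we have
\[
m^\alpha= n^{\frac{\alpha}{1-\alpha}+\alpha\eta\pm o(1)}<q/\lambda^2 .
\]
Hence $\varphi$ is satisfiable if and only if $\mathbb A$ returns a hitting set of size at most $nq/\lambda$. The logarithm of the total running time is
\[
O(\lambda q+m^\beta)\le n^{\theta+(1+\beta)\eta+o(1)} .
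\]
As $\eta$ can be arbitrarily small, Theorem~\ref{thm:two} follows from Theorem~\ref{thm:pcp}. For Theorem~\ref{thm:one}, take $\alpha=1/2-\eps$ and $\beta=0$, which gives $\theta<1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\noindent\textbf{Setting the parameters.} Let $d:=\lceil\sqrt{\log n}\rceil$. This determines $p$, $k$ and $\cL$. Put
\[
s:=\big\lceil\log\big(4|\cL|(q+1)^2\big)\big\rceil,\qquad t:=\lfloor(2/\delta)s^d\ln p\rfloor+1,\qquad w:=3tds^{d-1}.
\]
By~\eqref{eq:p} and $q\le n$ we have
\begin{equation}\label{eq:est}
\begin{gathered}
p,\,k\le2^{O(\sqrt{\log n})},\qquad n/p\le|\cL|\le3d\cdot8^d\cdot n,\\
s=O(\log n),\qquad s^d,\,t,\,w\le2^{O(\sqrt{\log n}\log\log n)} .
\end{gathered}
\end{equation}

\noindent\textbf{Construction of $H_q$.} Apply Lemma~\ref{lem:hyper} to $\varphi$, $d$, $q$ and $w$. For a sufficiently large constant $c$, the bounds on the running time, on $m$ and $N$, and on the edge size follow from~\eqref{eq:est}. Items (i) and (ii) follow from~\eqref{eq:est} and the next two lemmas.

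\begin{lem}[Completeness]
If $\varphi$ is satisfiable, then $\tau(H_q)\le k|\cL|$.
\end{lem}

\begin{lem}[Soundness]\label{lem:sound}
If $\varphi$ is unsatisfiable, then $\tau(H_q)>\dfrac{\delta nq}{8\Delta ps^{d-1}}$.
\end{lem}

Completeness is property (H1), so only soundness remains.

\subsection{Soundness}

Fix nonempty sets $R_1,\dots,R_d\subseteq\F$. For $x\in\F^d$ let
\[
T(x):=\big\{(x_1,\dots,x_{j-1},*,r_{j+1},\dots,r_d)\ \big|\ j\in[d]\text{ and }r_i\in R_i\text{ for all }i>j\big\}.
\]
These lines lead from the subgrid $R_1\times\dots\times R_d$ to $x$, one coordinate at a time. In particular, $x$ lies on the line of $T(x)$ in direction $d$. A \emph{seed} is now any function $\xi:R_1\times\dots\times R_d\to\F$.

\begin{lem}\label{lem:decode}
Suppose that every light line $\ell$ has a list $\Lambda_\ell\subseteq\cP$, and that $R_j$ separates $\Lambda_\ell$ whenever $\ell$ is light and has direction $j$. Then one can associate with every seed $\xi$ a function $f_\xi:\F^d\to\F$ so that the following holds.

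Let $X\subseteq\F^d$ be nonempty, and suppose that all lines in $W:=\bigcup_{x\in X}T(x)$ are light. Let $f:\bigcup W\to\F$ satisfy $f|_\ell\in\Lambda_\ell$ for all $\ell\in W$. Then there is a seed $\xi$ such that $f$ and $f_\xi$ agree on $X$.
\end{lem}
\begin{proof}
For $0\le j\le d$ let $U_j:=\F^j\times R_{j+1}\times\dots\times R_d$. Given $\xi$, we define functions $f_j:U_j\to\F$ by induction, starting with $f_0:=\xi$.

For $j\ge1$, the set $U_j$ is a disjoint union of lines in direction $j$. Let $\ell$ be one of them. Its points with $j$th coordinate in $R_j$ belong to $U_{j-1}$. Suppose that $\ell$ is light and that some $g\in\Lambda_\ell$ agrees with $f_{j-1}$ on these points. Then $g$ is unique, since $R_j$ separates $\Lambda_\ell$, and we put $f_j|_\ell:=g$. In all other cases we put $f_j|_\ell:=0$. Finally, $f_\xi:=f_d$. Note that $f_\xi$ depends on neither $X$ nor $f$.

Now let $X$ and $f$ be as in the statement. The lines of any $T(x)$ in direction $1$ cover $U_0$, so we can take $\xi:=f|_{U_0}$. Fix $x\in X$. We show by induction on $j$ that $f$ and $f_j$ agree on every line of $T(x)$ in direction $j$.

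Let $\ell=(x_1,\dots,x_{j-1},*,r_{j+1},\dots,r_d)$ be such a line. For $r\in R_j$ consider its point
\[
u=(x_1,\dots,x_{j-1},r,r_{j+1},\dots,r_d).
\]
If $j=1$, then $f(u)=f_0(u)$ by the choice of $\xi$. If $j>1$, then $u$ lies on the line
\[
(x_1,\dots,x_{j-2},*,r,r_{j+1},\dots,r_d)\in T(x),
\]
and $f(u)=f_{j-1}(u)$ by the induction hypothesis. So $f|_\ell$ is a member of $\Lambda_\ell$ that agrees with $f_{j-1}$ at all these points. By the definition of $f_j$, this gives $f_j|_\ell=f|_\ell$. The case $j=d$ yields $f(x)=f_\xi(x)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
Suppose that $S$ is a hitting set with $|S|\le\delta nq/(8\Delta ps^{d-1})$. Take the lists given by (H2). The number $h$ of heavy lines satisfies
\begin{equation}\label{eq:h}
h\cdot ps^{d-1}\le\frac{2|S|}{q}\cdot ps^{d-1}\le\frac{\delta n}{4\Delta}.
\end{equation}

Choose $R_1,\dots,R_d$ independently, each consisting of $s$ independent uniform elements of $\F$. By~\eqref{eq:sep}, the separation hypothesis of Lemma~\ref{lem:decode} fails with probability at most
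\[
|\cL|(q+1)^22^{-s}\le1/4 .
\]

Call a point $x\in\F^d$ \emph{bad} if $T(x)$ contains a heavy line. A line $(a_1,\dots,a_{j-1},*,a_{j+1},\dots,a_d)$ belongs to $T(x)$ exactly when $x_i=a_i$ for all $i<j$ and $a_i\in R_i$ for all $i>j$. The first condition holds for $p^{d-j+1}$ points $x$. The second holds with probability at most $(s/p)^{d-j}$. So each line belongs to $T(x)$ for at most $ps^{d-j}\le ps^{d-1}$ points $x$ in expectation. By~\eqref{eq:h} and Markov's inequality, there are more than $\delta n/(2\Delta)$ bad points with probability at most $1/2$.

We may therefore fix $R_1,\dots,R_d$ so that Lemma~\ref{lem:decode} applies and at most $\delta n/(2\Delta)$ points are bad. Call a clause \emph{good} if none of its variables is bad. At most $\delta n/2$ clauses are not good.

Since $\varphi$ is an unsatisfiable gap formula, every $f_\xi$ violates at least $\delta n$ clauses, and hence at least $\delta n/2$ good clauses. There are at most $p^{s^d}$ seeds. By Lemma~\ref{lem:kill}, there is a set $C_0$ of at most $t$ good clauses such that
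\begin{equation}\label{eq:kill}
\text{every $f_\xi$ violates a clause of $C_0$.}
\end{equation}
Let $X$ be the set of variables of $C_0$, and let $W:=\bigcup_{x\in X}T(x)$. Then $X$ is nonempty, $X\subseteq\bigcup W$, and all lines in $W$ are light. Since $|T(x)|\le ds^{d-1}$, we also have
\[
|W|\le3t\cdot ds^{d-1}=w .
\]
By (H2), there is a local solution $f$ on $W$ with $f|_\ell\in\Lambda_\ell$ for all $\ell\in W$. It satisfies every clause of $C_0$. By Lemma~\ref{lem:decode}, it agrees on $X$ with some $f_\xi$. This contradicts~\eqref{eq:kill}.
\end{proof}

\section{Some Consequences}\label{sec:consq}

We first record the matching upper bounds. They are not new; see~\cite{ckw,bep,nel}.

\begin{prop}\label{prop:alg}
For every integer $r\ge1$, \textsc{Min-Hitting-Set} can be approximated with ratio $r$ in time $2^{\lceil m/r\rceil}\cdot(mN)^{O(1)}$. It can be approximated with ratio $1+\sqrt m$ in polynomial time.
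\end{prop}
\begin{proof}
Split the vertices into $\lceil m/r\rceil$ groups of size at most $r$. By exhaustive search, find the fewest groups whose union is a hitting set. An optimal solution meets at most $\tau(H)$ groups, so the union has size at most $r\cdot\tau(H)$.

For the second statement, use the greedy algorithm if $N\le2^{\sqrt m}$. Otherwise take $r:=\lceil\sqrt m\rceil$, for which $2^{\lceil m/r\rceil}\le2N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ds}]
For the algorithm, we may assume that $G$ has no isolated vertices, as these belong to every dominating set. A maximal matching gives a vertex cover $K$ with $|K|\le2\vc(G)$. Let $H$ be the hypergraph on $K$ whose edges are the neighborhoods of the vertices outside $K$. Replacing each vertex of a dominating set that lies outside $K$ by one of its neighbors shows that $\tau(H)\le\gamma(G)$. So Proposition~\ref{prop:alg} dominates the vertices outside $K$ with at most $(1+\sqrt{|K|})\gamma(G)$ vertices. The greedy algorithm dominates $K$ with at most $(1+\ln|K|)\gamma(G)$ further vertices.

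For the lower bound, let $H=(V,E)$ be a hypergraph with at least one edge. Form the graph $G$ on $V\,\dot\cup\,E$ in which $V$ is a clique and each $e\in E$ is adjacent to its members. Then $\vc(G)\le m$, and every hitting set of $H$ dominates $G$. Conversely, a dominating set of $G$ becomes a hitting set, of no larger size, when each $e\in E$ in it is replaced by a member of $e$. An algorithm as in the statement would thus satisfy the hypothesis of Theorem~\ref{thm:two} with $\theta<1$.
\end{proof}

The treewidth of a graph is at most its vertex cover number, so the lower bound also holds with treewidth in place of $\vc(G)$.

\begin{proof}[Proof of Corollary~\ref{cor:curve}]
The greedy algorithm has ratio $O(m^\beta)$. Proposition~\ref{prop:alg} with $r:=\lceil m^{1-\beta}\rceil$ runs in polynomial time on these instances. This proves the upper bound.

For the lower bound, let $\alpha:=\mu-\eps$. Then $0<\alpha<1/2$, $\alpha<\beta$ and $\alpha+\beta<1$. Construct $H_q$ with $q$ as in~\eqref{eq:q}, so that the gap exceeds $m^\alpha$. We have
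\[
\lambda q= n^{\frac{\alpha}{1-\alpha}+\eta+o(1)}\qquad\text{and}\qquad m^\beta=n^{\frac{\beta}{1-\alpha}+\beta\eta\pm o(1)} .
\]
For sufficiently small $\eta>0$, this gives $\lambda q\le m^\beta\le n^{1-\Omega(1)}$. We can therefore repeat an edge until $N=2^{\lceil m^\beta\rceil}$. A polynomial time approximation with ratio $m^\alpha$ would then decide $\varphi$ in time $2^{O(m^\beta)}$, contrary to \SH.
\end{proof}

If all edges have size at most $r$, then the union of a maximal family of disjoint edges is an $r$-approximation. Thus there are three elementary guarantees: $r$, $1+\ln N$ and $1+\sqrt m$. One family of instances shows that all three have the optimal exponent.

\begin{cor}
Assume \SH\ and let $0<\eps<1$. Then \textsc{Min-Hitting-Set} has no polynomial time approximation with ratio $(r+\log N+\sqrt m)^{1-\eps}$, where $r$ is the maximum size of an edge.
\end{cor}
\begin{proof}
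Apply Theorem~\ref{thm:main} with $q:=\lceil n^{1-\eps/2}\rceil$. Each of $r$, $\log N$ and $\sqrt m$ is at most $n^{1+o(1)}$. The ratio is therefore at most $n^{1-\eps+o(1)}$, while the gap is $n^{1-\eps/2-o(1)}$. We could then decide $\varphi$ in time $2^{n^{1-\eps/2+o(1)}}$.
\end{proof}

\section{Conclusions}\label{sec:con}

Under \SH, the approximation threshold of set cover in terms of the number of sets is $m^{1/2}$, and below the threshold the grouping algorithm has the optimal running time exponent. Our bounds leave factors $m^{o(1)}$ undetermined. In particular, we do not know whether the sharp ratio $(1-\eps)\ln N$ remains hard when $m$ is polylogarithmic in $N$.

Two further questions seem natural. The first is whether the exponent $1/2$ can be derived from an assumption weaker than \SH; Theorem~\ref{thm:two} then gives only a smaller exponent. The second is whether dominating set has a polynomial time approximation with ratio about the square root of the treewidth, which would match our lower bound for that parameter.

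\end{document}
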